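\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\newcommand{\G}{\mathcal{G}}
\newcommand{\Ham}{\mathcal{H}}
\newcommand{\ep}{\varepsilon}
\newcommand{\re}{\mathbb{R}}
\newcommand{\lk}{\lambda_{k}}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmbibl}{Theorem}
\renewcommand{\thethmbibl}{\Alph{thmbibl}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\title{Finite time blow-up and sharp spectral gap conditions for Kirchhoff equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the global solvability of the Kirchhoff equation
$$u''+m(|A^{1/2}u|^{2})Au=0,$$
where $A$ is a nonnegative self-adjoint operator on a Hilbert space.

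We prove that smooth solutions can blow up in finite time, with no forcing term. The nonlinearity is a suitable rational function $m\geq 1$, or any function close to it in $C^{1}$. The operator can be the Dirichlet Laplacian on any bounded open set. The data can be taken in any prescribed non-quasi-analytic class, and in particular in all Gevrey classes of order greater than one.

In the opposite direction, we replace the spectral gap assumption of known global existence theorems by the divergence of an integral. We do this for degenerate equations with non-Lipschitz nonlinearities, and also for data in the energy space when $m$ is Lipschitz and strictly positive. In the latter case the blow-up result shows that the condition is optimal.

\medskip
\noindent{\bf Mathematics Subject Classification 2020 (MSC2020):} 35B44, 35L72, 35L80, 35L90.
\end{abstract}

\section{Introduction}

Let $A$ be a nonnegative self-adjoint operator with dense domain in a real Hilbert space $H$, and let $m:[0,+\infty)\to[0,+\infty)$ be continuous. This paper concerns the problem
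\begin{equation}\label{pbm}
u''(t)+m\left(|A^{1/2}u(t)|^{2}\right)Au(t)=0,\qquad u(0)=u_{0},\quad u'(0)=u_{1}.
\end{equation}
The model operator is the Dirichlet Laplacian, for which (\ref{pbm}) is Kirchhoff's equation for strings and membranes. One speaks of strict hyperbolicity when
\begin{equation}\label{sh}
\inf\{m(\sigma):\sigma\geq 0\}>0,
\end{equation}
and of weak hyperbolicity otherwise.

If $m$ is locally Lipschitz and satisfies (\ref{sh}), the problem is locally well posed in $D(A^{3/4})\times D(A^{1/4})$ (see \cite{ap}). Global solutions have been obtained under additional assumptions of three kinds.
\begin{enumerate}
\item[(G1)] The data are analytic \cite{bernstein,as,das} or quasi-analytic \cite{nishihara,gg-qa}.
\item[(G2)] The equation has a special structure: either $m$ is Pokhozhaev's nonlinearity \cite{poho,ckv}, or $A$ is dispersive and the data are small \cite{gh,das2}.
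\item[(G3)] The spectrum of the data has a sequence of wide gaps. This theory is due to Manfrin \cite{manfrin} (see also \cite{hiro1,hiro2}). Ghisi and Gobbino extended it to non-Lipschitz and degenerate nonlinearities in \cite{gg-gap}, and to the energy space, for smooth positive $m$, in \cite{gg-energy}.
\end{enumerate}

The central question of the subject is whether any such assumption is needed when $m$ is smooth and positive and the data are smooth. The preprint \cite{claim} announces global solvability for Sobolev data, but later papers, for instance \cite{hm}, list the question as open. The closest results on the negative side are due to Ghisi and Gobbino. In \cite{gg-road} they showed that a heteroclinic connection between two simple modes (solutions with a single Fourier component) produces blow-up for the equation \emph{with an external force}. In the recent preprint \cite{gg-bill} they constructed such a connection for a smooth positive $m$.

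In this paper we answer the question for the unforced equation. Theorem~\ref{thm:blow} gives a nonempty $C^{1}$-open set of positive nonlinearities for which solutions blow up in finite time, starting from data in any prescribed non-quasi-analytic class. Thus the gap assumption of \cite{gg-gap} cannot be dropped, and the quasi-analytic theorem of \cite{gg-qa} is sharp.

We also determine how far the gap assumption can be weakened. In Theorem~\ref{thm:osgood} we replace it by an Osgood condition, in the whole generality of \cite{gg-gap}. In Theorem~\ref{thm:energy} we obtain global solutions in the energy space whenever the logarithmic integral of the Fourier tails diverges. This contains the existence results of \cite{gg-qa} and \cite{gg-energy}, and it is optimal by Corollary~\ref{cor}.

Our singular solution follows the itinerary proposed in \cite{gg-road}. It stays near a simple mode with frequency $\lk$, where $\lambda_{k+1}/\lk\to q>1$, for $n_{k}$ half-periods. Meanwhile the next component grows from a size exponentially small in $n_{k}$, and then it takes over the energy. The total time is comparable with $\sum n_{k}/\lk$, and the convergence of this series corresponds to non-quasi-analyticity.

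Without a force, every component is present from the start and never disappears. One must therefore aim each transition through the initial data, and keep infinitely many dormant components small. We achieve this with a large ratio $q$. The connection of \cite{gg-bill} has ratio close to one, so we build a different one. As in that paper, we first solve a discontinuous model and then smooth it. The use of a small, strongly scattering center is in the spirit of \cite{bm}. The shadowing argument adapts the boundary value technique of \cite{shil} and the topological method of \cite{zg}.

Section~\ref{sec:prelim} fixes the notation and recalls two known theorems. Section~\ref{sec:main} contains our statements, and section~\ref{sec:proofs} their proofs.

\section{Preliminaries}\label{sec:prelim}

As in \cite{gg-gap}, we suppose that $H$ has an orthonormal basis $\{e_{k}\}$ with $Ae_{k}=\lk^{2}e_{k}$ and $\lk\geq 0$. A \emph{solution} on an interval $J$ is a function $u\in C^{0}(J;D(A^{1/2}))\cap C^{1}(J;H)$ that satisfies the equation componentwise. We set
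$$x_{k}:=\lk\langle u,e_{k}\rangle,\qquad p_{k}:=\langle u',e_{k}\rangle,\qquad z_{k}:=(x_{k},p_{k}),$$
and we call $z_{k}$ the \emph{mode} with frequency $\lk$. The equation becomes
\begin{equation}\label{sys}
x_{k}'=\lk p_{k},\qquad p_{k}'=-\lk c\,x_{k},\qquad c:=m(\sigma),\qquad \sigma:=\sum_{k}x_{k}^{2}.
\end{equation}
Its Hamiltonian is $\Ham:=\sum_{k}p_{k}^{2}+M(\sigma)$, where $M(\sigma):=\int_{0}^{\sigma}m(s)\,ds$.

For a weight $\varphi:[0,+\infty)\to(0,+\infty)$, and for $r>0$ and $\alpha\geq 0$, we consider the Hilbert spaces
$$\G_{\varphi,r,\alpha}:=\Bigl\{v\in H:\sum_{k}\lk^{4\alpha}\langle v,e_{k}\rangle^{2}e^{r\varphi(\lk)}<+\infty\Bigr\}.$$
Their intersection over all $r>0$ is denoted by $\G_{\varphi,\infty,\alpha}$.

A continuity modulus is a continuous, increasing, subadditive function $\omega$ on $[0,+\infty)$ with $\omega(0)=0$. It satisfies
\begin{equation}\label{omega}
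\omega(ab)\leq(1+a)\,\omega(b)\qquad\forall a,b\geq 0.
\end{equation}
The setting of \cite{gg-gap} is the following.
\begin{enumerate}
\item[(S)] There are a continuity modulus $\omega$ and constants $L$, $\Lambda$ such that $|m(a)-m(b)|\leq L\,\omega(|a-b|)$ for all $a,b\geq 0$. For all $s>0$ the weight satisfies
$$s\,\omega(1/s)\leq\Lambda\varphi(s)\qquad\mbox{or}\qquad s\leq\Lambda\varphi\left(s/\sqrt{\omega(1/s)}\right)$$
in the strictly and in the weakly hyperbolic case, respectively. The data belong to $\G_{\varphi,\infty,3/4}\times\G_{\varphi,\infty,1/4}$.
\end{enumerate}

\begin{thmbibl}[\cite{ap}]\label{thm:ap}
Let $m$ be locally Lipschitz and satisfy (\ref{sh}). For data in $D(A^{3/4})\times D(A^{1/4})$, problem (\ref{pbm}) has a local solution such that $(u,u')$ is continuous with values in this space. The solution is unique in this class.
\end{thmbibl}

\begin{thmbibl}[{\cite[Theorem~3.1]{gg-gap}}]\label{thm:gap}
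Assume (S). Let $\beta=2$ in the strictly hyperbolic case and $\beta=3$ in the weakly hyperbolic case. Suppose that, along some sequence $\rho_{n}\to+\infty$, each of the sums
$$\sum_{\lk>\rho_{n}}\lk\,x_{k}(0)^{2}\exp\left(\rho_{n}^{\beta}\varphi(\lk)\right),\qquad\sum_{\lk>\rho_{n}}\lk\,p_{k}(0)^{2}\exp\left(\rho_{n}^{\beta}\varphi(\lk)\right)$$
is at most $\rho_{n}$. Then (\ref{pbm}) has a global solution, and $(u,u')$ is continuous with values in $\G_{\varphi,r,3/4}\times\G_{\varphi,r,1/4}$ for every $r>0$.
\end{thmbibl}

\section{Main results}\label{sec:main}

For blow-up we need the following assumption on the operator.
\begin{enumerate}
\item[(W)] The frequencies $\lk$ include an increasing unbounded sequence in which the ratio of consecutive terms tends to $1$.
\end{enumerate}
By Weyl's law, (W) holds for the Dirichlet Laplacian on every bounded open subset of $\re^{d}$, and in particular for the string.

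\begin{thm}[Blow-up]\label{thm:blow}
There exist positive numbers $\kappa_{1}$, $\kappa_{2}$, $\ep_{0}$ and a positive integer $n$ such that the function
$$m_{*}(\sigma):=1+\frac{\kappa_{1}}{1+(\kappa_{2}\sigma)^{n}}$$
has the following property. Let $m$ be a $C^{1}$ function satisfying (\ref{sh}) and $\|m-m_{*}\|_{C^{1}([0,2])}\leq\ep_{0}$. Let $A$ satisfy (W), and let $\varphi$ be a nondecreasing weight with
\begin{equation}\label{nqa}
\int_{1}^{+\infty}\frac{\varphi(s)}{s^{2}}\,ds<+\infty.
\end{equation}

Then there exist $T\in(0,+\infty)$ and a solution $u$ on $[0,T)$, which belongs to $C^{1}([0,T);\G_{\varphi,r,\alpha})$ for all $r>0$ and $\alpha\geq 0$, such that
$$\lim_{t\to T^{-}}\left(|A^{\alpha}u(t)|+|A^{\alpha-1/2}u'(t)|\right)=+\infty\qquad\forall\alpha>1/2.$$
Moreover, $(u(t),u'(t))$ has no limit in $D(A^{1/2})\times H$ as $t\to T^{-}$.
\end{thm}

The admissible nonlinearities include polynomials. The weight $\varphi(s)=1+s/\log^{2}(e^{2}+s)$ gives data that lie in every Gevrey class of order greater than one.

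The next result strengthens Theorem~\ref{thm:gap}.

\begin{thm}[Global existence in the general setting]\label{thm:osgood}
Assume (S). Let $\gamma=1$ if $M$ is unbounded, and $\gamma=2$ otherwise. Set
$$\Theta(r):=\inf_{\rho\geq 1}\Bigl\{\rho^{\gamma}+\sum_{\lk>\rho}\lk|z_{k}(0)|^{2}e^{r\varphi(\lk)}\Bigr\}.$$
If $\displaystyle\int_{1}^{+\infty}\frac{dr}{\Theta(r)}=+\infty$, then the conclusion of Theorem~\ref{thm:gap} holds.
\end{thm}

For Lipschitz nonlinearities we can work in the energy space.

\begin{thm}[Global existence in the energy space]\label{thm:energy}
Let $m$ be locally Lipschitz and satisfy (\ref{sh}). Let $(u_{0},u_{1})\in D(A^{1/2})\times H$, and set $R(\rho):=\sum_{\lk>\rho}|z_{k}(0)|^{2}$. Assume that
\begin{equation}\label{logint}
\int_{1}^{+\infty}\frac{1}{\rho^{2}}\log^{+}\frac{1}{R(\rho)}\,d\rho=+\infty,
\end{equation}
where $\log^{+}(1/0):=+\infty$. Then (\ref{pbm}) has a global solution with constant Hamiltonian.
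\end{thm}

\begin{cor}[The threshold]\label{cor}
Let $A$ satisfy (W), and let $\varphi$ be a nondecreasing weight. The following statements are equivalent.
\begin{enumerate}
\item[(i)] The integral in (\ref{nqa}) diverges.
\item[(ii)] For every smooth $m$ satisfying (\ref{sh}), all data in $D(A^{1/2})\times H$ with $R(\rho)\leq e^{-\varphi(\rho)}$ for large $\rho$ have a global solution with constant Hamiltonian.
\end{enumerate}
\end{cor}

\begin{rmk}
The gap assumption of Theorem~\ref{thm:gap} with exponent $\beta$ gives $\Theta(\rho_{n}^{\beta})\leq 3\rho_{n}^{\gamma}$ for large $n$. Since $\Theta$ is nondecreasing, the integral of $1/\Theta$ over $[\rho_{n}^{\beta}/2,\rho_{n}^{\beta}]$ is at least $\rho_{n}^{\beta-\gamma}/6$. Hence Theorem~\ref{thm:osgood} applies whenever $\beta\geq\gamma$.

It was observed in \cite{gg-gap} that $\beta>1$ and $\beta>2$ suffice in the two cases. We reach both endpoints, and $\beta=1$ is enough also for degenerate equations if $M$ is unbounded. Much narrower gaps are allowed as well: it suffices that $\Theta(r_{n})\leq nr_{n}$ along a sequence with $r_{n+1}\geq 2r_{n}$.
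\end{rmk}

\begin{rmk}
In \cite{gg-energy} it is required that $\rho^{-1}\log(1/R(\rho))\to+\infty$ along a sequence. In \cite{gg-qa} the data lie in $\G_{\varphi,r,3/4}\times\G_{\varphi,r,1/4}$, with $\varphi$ increasing and violating (\ref{nqa}). Both assumptions imply (\ref{logint}).

The optimality in Corollary~\ref{cor} concerns conditions given by a bound on $R$. The classes of \cite{manfrin,hiro1,hiro2} exploit higher derivatives of $m$ and are of a different form, and we do not claim to contain them.
\end{rmk}

\begin{rmk}
Theorem~\ref{thm:blow} rules out a global existence theorem for general smooth positive $m$. It does not decide the case of the particular nonlinearity $m(\sigma)=1+\sigma$, or of any other increasing one. We also do not know whether Theorem~\ref{thm:osgood} is optimal when $m$ is not Lipschitz.
\end{rmk}

\section{Proofs}\label{sec:proofs}

\subsection{Preliminaries}

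With finitely many modes, (\ref{sys}) is a system of ordinary differential equations. It conserves $\Ham$, and therefore its solutions are global. A \emph{Galerkin approximation} of (\ref{pbm}) is a solution of this kind whose data are the projections of $(u_{0},u_{1})$ on the first $N$ basis vectors. Its Hamiltonian is at most $\Ham_{0}:=|u_{1}|^{2}+M(|A^{1/2}u_{0}|^{2})$.

All our solutions are obtained through the following standard lemma.

\begin{lemma}\label{lem:compact}
Let $u^{N}$ be solutions on $[0,T]$ whose data converge in $D(A^{1/2})\times H$. Assume that $\sum_{k}|z_{k}^{N}(t)|^{2}$ is bounded, and that $\sum_{\lk>\rho}|z_{k}^{N}(t)|^{2}\to 0$ as $\rho\to+\infty$, both uniformly in $N$ and $t$. Then a subsequence converges to a solution in $C^{0}([0,T];D(A^{1/2}))\cap C^{1}([0,T];H)$.
\end{lemma}

\begin{proof}
For fixed $\rho$ the functions $\sum_{\lk\leq\rho}(x_{k}^{N})^{2}$ are equi-Lipschitz, and they approximate $\sigma^{N}$ uniformly in $N$ as $\rho\to+\infty$. Hence $\sigma^{N}$ and $c^{N}$ converge uniformly along a subsequence. The operator $A$ is bounded on the frequencies $\lk\leq\rho$, so the corresponding projections of $u^{N}$ converge by continuous dependence for linear equations. The remainders are uniformly small.
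\end{proof}

\subsection{A criterion for blow-up}

\paragraph{Nodes and steps}
Let $m$ be of class $C^{1}$ and satisfy (\ref{sh}), and let $E>0$. We consider finite systems (\ref{sys}) with positive frequencies, on the level $\Ham=E$.

A \emph{node} for mode $k$ is a state with $p_{k}=0$ and $x_{k}\neq 0$. The other modes are called \emph{passive}. They can be prescribed freely as long as their own Hamiltonian is less than $E$. They determine $x_{k}$ up to its sign, which does not affect $c$. The \emph{regular step} issuing from a node is the piece of trajectory that ends at the next zero of $p_{k}$. At that time $x_{k}$ has the opposite sign.

Along any piece of trajectory, each mode solves a linear system with coefficient $c(t)$. The solution operator of this system is the \emph{transfer matrix} of the mode. Its determinant is $1$.

Let $\ell$ and $c_{0}(t)$ be the duration and the coefficient of the regular step of a single mode with frequency $1$. We set
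$$V:=\int_{0}^{\ell}\frac{|c_{0}'(t)|}{c_{0}(t)}\,dt,\qquad W:=\ell\int_{0}^{\ell}c_{0}(t)\,dt,\qquad\theta:=\frac18<e^{-2}.$$

\begin{defn}\label{def:casc}
We say that $m$ is \emph{cascading} if there exist $E>0$, $q\geq 100$, $t_{*}>0$, an interval $I=[a_{0},a_{1}]\subseteq[-1,1]$, and two systems $(a^{\pm},b^{\pm})$ of linear coordinates on $\re^{2}$, with the following properties.
\begin{enumerate}
\item[(C1)] For each sign, consider two modes with frequencies $1$ and $q^{\pm1}$. Every point with $|a^{\pm}|\leq\theta$ and $|b^{\pm}|\leq 1$ is the passive part of a node for the first mode. Along the regular step, the transfer matrix $S$ of the second mode, written in the coordinates $(a^{\pm},b^{\pm})$, satisfies
$$1+|S_{12}|+|S_{21}|<\theta|S_{11}|.$$
\item[(C2)] Consider two modes with frequencies $1$ and $q$. Every point with $a^{+}\in I$ and $|b^{+}|\leq\theta$ is the passive part of a node for the first mode. Start from this node with $x_{1}>0$. Then $p_{2}(t_{*})\neq 0$. At the first zero of $p_{2}$ after $t_{*}$ we have $x_{2}>0$, and the coordinates of the first mode satisfy $|b^{-}|<1$. Moreover, they satisfy $a^{-}<-\theta$ if we started with $a^{+}=a_{0}$, and $a^{-}>\theta$ if we started with $a^{+}=a_{1}$.
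\item[(C3)] $V<q/20$ and $W<q^{3}/4000$.
\end{enumerate}
The piece of trajectory in (C2) is called a \emph{transition}. A \emph{step} is a regular step or a transition.
\end{defn}

Since $\det S=1$, the relation $(\tilde a,\tilde b)=S(a,b)$ is equivalent to
\begin{equation}\label{cross}
a=\frac{\tilde a-S_{12}b}{S_{11}},\qquad\tilde b=\frac{S_{21}\tilde a+b}{S_{11}}.
\end{equation}
Under (C1), both right-hand sides are at most $\theta\max\{|\tilde a|,|b|\}$ in absolute value.

\begin{prop}\label{prop:crit}
If $m$ is cascading, then the conclusion of Theorem~\ref{thm:blow} holds for every $A$ satisfying (W) and every nondecreasing $\varphi$ satisfying (\ref{nqa}).
\end{prop}

The rest of this subsection proves the proposition. The letter $C$ denotes constants that depend only on $m$ and on the objects in Definition~\ref{def:casc}.

\paragraph{Steps with many modes}
Take a node for mode $k$ in any finite system, and rescale time so that the frequencies become $\mu_{j}:=\lambda_{j}/\lk$. Given $\eta>0$, we call the node \emph{admissible} if its passive modes, with at most one exception, satisfy
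\begin{equation}\label{small}
\sum_{j}(1+\mu_{j})|z_{j}|^{2}\leq\eta.
\end{equation}
The exceptional mode is called the \emph{partner}. It must have frequency within $\eta$ of $q^{\pm1}$, and lie in the corresponding compact set of (C1) or (C2). The node and its regular step are \emph{quiet} if (\ref{small}) holds with the sum taken over all passive modes.

\begin{lemma}\label{lem:steps}
There is $\eta\in(0,1)$, independent of the number of modes and of their frequencies, for which all passive modes as above define a node, and the following statements hold for the corresponding step.
\begin{enumerate}
\item[(1)] We have $|x_{k}(0)|\geq 1/C$. The step depends continuously on the node, its rescaled duration lies in $[1/C,C]$, and along it
\begin{equation}\label{crude}
C^{-1}|z_{j}(0)|\leq|z_{j}(t)|\leq C|z_{j}(0)|\qquad\mbox{for every }j.
\end{equation}
The same bounds hold for the transfer matrices applied to any vector.
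\item[(2)] The conclusions of (C1) and (C2) hold for mode $k$ and its partner.
\item[(3)] In a quiet step, the inverse of every transfer matrix has norm at most $e^{V/2+1}$ with respect to $(c_{0}(0)x^{2}+p^{2})^{1/2}$.
\item[(4)] There is a Lipschitz function $g$, with $1/C\leq g\leq C$, that has the following property. Let $P$ be a set of passive modes with $\mu_{j}\leq 4/q^{2}$. At the node, set
$$w:=\Bigl(\sum_{l\in P}x_{l}^{2},\sum_{l\in P}p_{l}^{2}\Bigr),\qquad\varrho:=\sum_{l\in P}\mu_{l}|z_{l}|^{2}+\sum_{l\notin P\cup\{k\}}|z_{l}|^{2}.$$
With respect to $\|z\|_{w}:=(g(w)x^{2}+p^{2})^{1/2}$, the transfer matrix of a mode $j\in P$ has norm at most $\exp(C\mu_{j})$. In a quiet step its norm is at most $\exp(10W\mu_{j}^{2}+C\mu_{j}\varrho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Conservation of $\Ham$ bounds the modes and confines $c$ between two positive constants. Hence the zeros of $p_{j}$ are simple unless $z_{j}\equiv 0$, and the bounds on the duration follow. Let $D(t)$ be the sum in (\ref{small}). We have
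$$(p_{j}^{2}+cx_{j}^{2})'=c'x_{j}^{2},\qquad|c'|\leq C(1+D).$$
For small $\eta$, a continuity argument gives $D(t)\leq C\eta$ and $|c'|\leq C$ along the step. This yields (\ref{crude}).

The modes in (\ref{small}) thus contribute $O(\eta)$ to $\sigma$ in the $C^{1}$ norm. As $\eta\to 0$, the step converges uniformly to a step of the two-mode system, or of a single mode if it is quiet, and $c$ converges in $C^{1}$. Conditions (C1) and (C2) are strict inequalities on compact sets, so we obtain (2) and the rest of (1). In a quiet step $\log(p_{j}^{2}+cx_{j}^{2})$ varies by at most $V+o(1)$, and $c=c_{0}(0)+o(1)$ at both ends. This gives (3).

For small $w=(w_{1},w_{2})$, let $\xi$ be the solution of
$$\xi''+m(\xi^{2}+w_{1})\xi=0,\qquad\xi'(0)=0,\qquad\xi(0)>0,\qquad M(\xi(0)^{2}+w_{1})=E-w_{2}.$$
Let $g(w)$ be the mean of $m(\xi^{2}+w_{1})$ between $0$ and the first positive zero of $\xi'$. This zero is simple, so $g$ is Lipschitz by Gronwall's lemma. The first bound in (4) is also a consequence of Gronwall's lemma.

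Consider now a quiet step, with duration $\ell'$, and let $\bar c$ be the mean of $c$ over it. By (\ref{crude}) we have $\sigma(t)=x_{k}(t)^{2}+w_{1}+O(\varrho)$, and therefore also $|x_{k}(0)|=\xi(0)+O(\varrho)$. Comparison with $\xi$ gives $|\bar c-g|\leq C\varrho$, where $g=g(w)$. In the variables $(\sqrt g\,x_{j},p_{j})$, mode $j$ solves a linear system with matrix
$$B(t)=\mu_{j}\sqrt g\begin{pmatrix}0&1\\-c(t)/g&0\end{pmatrix}.$$
We have $\int\|B\|\leq h:=\mu_{j}\ell'\sqrt g\,(1+\bar c/g)$. For small $\eta$ it follows that $h^{2}\leq 5W\mu_{j}^{2}\leq 1$, by (C3). The transfer matrix differs from $\mathrm{Id}+\int B$ by at most $e^{h}-1-h\leq h^{2}$. Furthermore, $\int B$ differs by at most $C\mu_{j}\varrho$ from a skew-symmetric matrix with norm at most $h$. So the transfer matrix has norm at most $1+2h^{2}+C\mu_{j}\varrho$.
\end{proof}

\paragraph{Choice of the parameters}
We fix $\eta$ as in the lemma. We then fix an integer $d\geq 1$ such that $(2+q)|z|^{2}\leq\eta/3$ whenever the coordinates of $z$, in either system, are at most $\theta^{d}$ in absolute value. From now on $C$ may depend on $d$.

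By (W) we can select frequencies, again denoted by $\lk$, with $\lambda_{k+1}/\lk\to q$. All the other modes will be zero. By (\ref{nqa}) and the monotonicity of $\varphi$, the sequence $f_{k}:=(\varphi(\lambda_{k+1})+\sqrt{\lk})/\lk$ is summable. Choose a summable sequence $\hat f_{k}\geq f_{k}$ with $\hat f_{k}/f_{k}\to+\infty$, and set $\tau_{k}:=\sum_{l}2^{-|k-l|}\hat f_{l}$. Then $\sum\tau_{k}<+\infty$ and $1/2\leq\tau_{k+1}/\tau_{k}\leq 2$.

Let $n_{k}$ be the least even integer with $n_{k}\geq\lk\tau_{k}$. Then
\begin{equation}\label{nk}
n_{k}\geq\sqrt{\lk},\qquad n_{k}/\varphi(\lambda_{k+1})\to+\infty.
\end{equation}
We discard finitely many terms and number the remaining ones from $0$. In this way we can assume that $\lambda_{0}\geq 1$, that $n_{0}$ is as large as needed in terms of $d$ and of the constants $C$, and that
\begin{gather}
\left|\frac{\lambda_{k\pm1}}{\lk}-q^{\pm1}\right|\leq\eta,\qquad\frac q5\leq\frac{n_{k+1}}{n_{k}}\leq 5q,\qquad\sum_{k}\frac{n_{k}+1}{\lk}\leq 1,\label{par1}\\
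\sum_{j\geq 1}(1+\lambda_{j})e^{-2n_{j-1}}+\sum_{j\geq 0}(1+\lambda_{j})e^{-2n_{j+1}}\leq\frac\eta3.\label{par2}
\end{gather}

\paragraph{Broken trajectories}
Fix $N$ and consider the modes $0,\ldots,N$. We look for a trajectory through nodes labelled by $(k,i)$, with $0\leq k\leq N$ and $0\leq i\leq n_{k}$, in lexicographic order. Here $(k,i)$ is a node for mode $k$ at which $x_{k}$ has sign $(-1)^{i}$. The step that leaves it is regular if $i<n_{k}$. It is a transition to mode $k+1$ if $i=n_{k}$ and $k<N$. The steps with first index $k$ form \emph{stage} $k$.

At $(k,i)$, mode $k+1$ is called \emph{incoming} if $i\geq d$, and mode $k-1$ is called \emph{outgoing} if $i\leq n_{k}-d$. The remaining modes $j>k$ are \emph{future}, and the remaining modes $j<k$ are \emph{past}.

Our unknowns are the states of the incoming, outgoing and future modes at all nodes. They range in the compact convex set $\mathcal K$ defined by
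\begin{align*}
\mbox{incoming:}\quad&|a^{+}_{k,i}|\leq\theta^{n_{k}-i},\quad|b^{+}_{k,i}|\leq\theta^{n_{k}-i+1},\quad a^{+}_{k,n_{k}}\in I;\\
\mbox{outgoing:}\quad&|a^{-}_{k,i}|\leq\theta^{i+1},\quad|b^{-}_{k,i}|\leq\theta^{i};\\
\mbox{future:}\quad&|z_{j}|\leq e^{-n_{j-1}}.
\end{align*}
A point of $\mathcal K$ determines a broken trajectory, one step after another. At each node the past modes keep the value they had at the end of the previous step. The other passive modes are given by the unknowns, and $x_{k}$ is determined by $\Ham=E$.

\paragraph{Estimate of the past modes}
We prove by induction along the nodes that every past mode satisfies
\begin{equation}\label{past}
|z_{j}|\leq e^{-n_{j+1}}.
\end{equation}
As long as this is true, the nodes are admissible by (\ref{par2}) and the choice of $d$, so the construction can proceed. Indeed, for $i<d$ the partner is the outgoing mode, and for $i>n_{k}-d$ it is the incoming mode (when these modes exist). For $d\leq i\leq n_{k}-d$ the node is quiet, and either of them can serve as the partner. In particular, each stage has at most $2d$ steps that are not quiet.

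At the node $(j+1,n_{j+1}-d)$ we have $|z_{j}|\leq C\theta^{n_{j+1}}$. By (\ref{crude}), a bound of the same form holds up to the node $(j+2,0)$. From there on, in stage $k$, we apply Lemma~\ref{lem:steps}(4) with $P=\{0,\ldots,k-2\}$. This is possible because $\lambda_{l+1}/\lambda_{l}\geq q/2$.

By the bounds that define $\mathcal K$ and the inductive hypothesis, the sum of $\varrho$ over the quiet steps of stage $k$ is at most
$$C\sum_{i\geq 0}\theta^{2i}+n_{k}\sum_{l\geq k+2}e^{-2n_{l-1}}+\frac{n_{k}}{\lk}\sum_{l}\lambda_{l}e^{-2n_{l+1}}\leq C.$$
In one step of stage $k$, the vector $w$ changes by at most $C\lk^{-1}\sum_{l}\lambda_{l}e^{-2n_{l+1}}$. It changes by a further $O(e^{-2n_{k}})$ when mode $k-1$ joins $P$. By (\ref{par1}) and (\ref{par2}), its total variation along the nodes is at most $C$. Since $g$ is Lipschitz, all the changes of the norm $\|\cdot\|_{w}$ together cost a factor $C$. Therefore
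$$|z_{j}|\leq C\theta^{n_{j+1}}\exp\Bigl(\sum_{k\geq j+2}\Bigl[10W\frac{\lambda_{j}^{2}}{\lk^{2}}\,n_{k}+C\frac{\lambda_{j}}{\lk}\Bigr]\Bigr).$$
The second terms have a bounded sum. By (\ref{par1}) and (C3), the first terms add up to at most
$$10W\,n_{j+1}\sum_{l\geq 2}\Bigl(\frac2q\Bigr)^{2l}(5q)^{l-1}\leq\frac{1000\,W}{q^{3}}\,n_{j+1}\leq\frac{n_{j+1}}{2}.$$
Hence $|z_{j}|\leq Ce^{-3n_{j+1}/2}$. This implies (\ref{past}) because $n_{0}$ is large.

\paragraph{The fixed point}
Given a point of $\mathcal K$, we use its broken trajectory to define new values of the unknowns, marked with a hat.
\begin{itemize}
\item Consider a regular step at both ends of which a mode is incoming, or at both ends of which it is outgoing. Let $S$ be the transfer matrix of this mode. Omitting the indices $k$ and $\pm$, we set
$$\hat a_{i}:=\frac{a_{i+1}-S_{12}b_{i}}{S_{11}},\qquad\hat b_{i+1}:=\frac{S_{21}a_{i+1}+b_{i}}{S_{11}}.$$
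At the free ends we set $\hat b^{+}_{k,d}:=0$ and $\hat a^{-}_{k,n_{k}-d}:=0$.
\item Let $(a_{k}^{*},b_{k}^{*})$ be the coordinates $(a^{-},b^{-})$ of mode $k$ at the end of the transition that leaves $(k,n_{k})$. Let $\pi_{I}$ be the projection of $\re$ onto $I$. We set
$$\hat b^{-}_{k+1,0}:=b_{k}^{*},\qquad\hat a^{+}_{k,n_{k}}:=\pi_{I}\left(a^{+}_{k,n_{k}}-a_{k}^{*}+a^{-}_{k+1,0}\right).$$
\item Mode $j$ is future at the nodes that precede $(j-1,d)$. We define $\hat z_{j}$ at these nodes by pulling back the state of mode $j$ at $(j-1,d)$ with the inverse transfer matrices.
\end{itemize}

This map is continuous. The new incoming and outgoing states satisfy the bounds of $\mathcal K$, by Lemma~\ref{lem:steps}(2) and the observation after (\ref{cross}). For the future modes, Lemma~\ref{lem:steps}(1) and (3) give
$$|\hat z_{j}|\leq C\theta^{n_{j-1}}\exp\Bigl(\sum_{k\leq j-2}\left[(V/2+1)n_{k}+C\right]\Bigr).$$
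We have $C\leq n_{k}$, and $\sum_{k\leq j-2}n_{k}\leq 6n_{j-1}/q$ by (\ref{par1}). By (C3) the exponent is at most $n_{j-1}/2$, so $|\hat z_{j}|\leq e^{-n_{j-1}}$. Hence $\mathcal K$ is mapped into itself, and Brouwer's theorem provides a fixed point.

At the fixed point, $a^{+}_{k,n_{k}}$ cannot equal $a_{0}$. Otherwise $a_{k}^{*}<-\theta\leq a^{-}_{k+1,0}$, and the new value would be larger than $a_{0}$. For the same reason it cannot equal $a_{1}$. So it is interior to $I$, and therefore $a_{k}^{*}=a^{-}_{k+1,0}$. Together with (\ref{cross}), this shows that no passive mode jumps at any node. The remaining mode does not jump either, because $\Ham=E$ on both sides and the signs agree. We have found a true solution $u^{N}$.

\paragraph{Conclusion}
Let $t_{k}^{N}$ be the time at which $u^{N}$ reaches the node $(k,0)$. By Lemma~\ref{lem:steps}(1), for $k<N$ the difference $t_{k+1}^{N}-t_{k}^{N}$ lies between $n_{k}/(C\lk)$ and $Cn_{k}/\lk$. Moreover,
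\begin{equation}\label{final}
|z_{j}(t)|\leq Ce^{-n_{j-1}}\quad\mbox{on }[0,t_{j-1}^{N}],\qquad\quad|z_{k}(t)|\geq 1/C\quad\mbox{on }[t_{k}^{N},t_{k+1}^{N}].
\end{equation}

Along a subsequence, the initial data converge and $t_{k}^{N}\to t_{k}$ for every $k$. The times $t_{k}$ increase to a limit $T\in(0,+\infty)$, by (\ref{par1}). The first bound in (\ref{final}) allows us to apply Lemma~\ref{lem:compact} on every compact subinterval of $[0,T)$. We obtain a solution $u$ on $[0,T)$ that satisfies (\ref{final}) with $t_{k}$ in place of $t_{k}^{N}$.

The first bound and (\ref{nk}) give the stated regularity. The second bound gives
$$|A^{\alpha}u(t)|^{2}+|A^{\alpha-1/2}u'(t)|^{2}\geq\lk^{4\alpha-2}/C\qquad\forall t\in[t_{k},t_{k+1}].$$
It also shows that the trajectory is not relatively compact in $D(A^{1/2})\times H$, so there is no limit as $t\to T^{-}$. This proves Proposition~\ref{prop:crit}.\qed

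\subsection{Proof of Theorem~\ref{thm:blow}}

It remains to construct cascading nonlinearities.

\paragraph{A discontinuous model}
Let $q$ be large, with $q-1/4\in4\mathbb N$. We set
$$\delta:=q^{-3/2},\qquad\Omega:=\frac2\pi\,q^{5/2},\qquad E:=1+\Omega^{2}\delta^{2},\qquad m_{0}(\sigma):=\begin{cases}\Omega^{2}&\mbox{if }\sigma<\delta^{2},\\1&\mbox{if }\sigma\geq\delta^{2}.\end{cases}$$
Note that $\Omega\delta=2q/\pi$. A trajectory that crosses $\sigma=\delta^{2}$ transversally is obtained by joining harmonic motions. We first verify (C1) and (C2) for $m_{0}$. The symbols $O$ and $o$ refer to $q\to+\infty$, and they are uniform with respect to the initial node.

We write $(x,p)$ for the mode with frequency $1$, and $(y,v)$ for the mode with frequency $\mu=q^{\pm1}$. The \emph{disk} is the set $\sigma=x^{2}+y^{2}<\delta^{2}$. On the level $E$, the quantity $p^{2}+v^{2}-1$ equals $\Omega^{2}(\delta^{2}-\sigma)$ in the disk and $\delta^{2}-\sigma$ outside. So the trajectory is in the disk exactly when $p^{2}+v^{2}>1$.

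For $\delta^{2}<\sigma\leq 100\delta^{2}$ we have
\begin{equation}\label{convex}
\sigma''=2(p^{2}-x^{2})+2\mu^{2}(v^{2}-y^{2})\geq2\min\{1,\mu^{2}\}\left(\tfrac12-100q^{2}\delta^{2}\right)>0.
\end{equation}
Hence, after a transversal exit, the trajectory cannot return to the disk before $\sigma$ reaches $100\delta^{2}$.

\paragraph{Coordinates}
Let $\psi:=\pi\mu/2$. Let $\zeta:=2/\Omega$ if $\mu=q$, and $\zeta:=2\delta$ if $\mu=1/q$. We define $(a^{\pm},b^{\pm})=(a,b)$ by
$$\zeta a:=y\cos\psi+v\sin\psi,\qquad\zeta b:=y\cos\psi-v\sin\psi.$$
Observe that $\sin2\psi$ equals $1/\sqrt2$ in the first case and $\sin(\pi/q)$ in the second.

A flight outside the disk, with duration $\pi/2+\xi/\mu$, takes the point with coordinates $(a,b)$ to
\begin{equation}\label{in}
y=\zeta\,\frac{a\sin(2\psi+\xi)-b\sin\xi}{\sin2\psi},\qquad v=\zeta\,\frac{a\cos(2\psi+\xi)-b\cos\xi}{\sin2\psi}.
\end{equation}
The same flight takes a point $(y,v)$ to the point with coordinates
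\begin{equation}\label{out}
\zeta a=y\cos(2\psi+\xi)+v\sin(2\psi+\xi),\qquad\zeta b=y\cos\xi+v\sin\xi.
\end{equation}
If the duration is $\pi/2+O(\delta)$, then $\xi=o(\sin2\psi)$ in both cases.

For $|a|,|b|\leq 1$ we have $y=O(\delta)$ and $v=o(1)$. These points therefore define nodes, which lie outside the disk, with $x(0)=1+o(1)$. We denote by $(x_{\rm e},p_{\rm e},y_{\rm e},v_{\rm e})$ the state at the first entry into the disk, and by $s$ the time elapsed since the entry, multiplied by $\Omega$. In the disk,
\begin{equation}\label{inside}
x=\frac{\Gamma}{\Omega}\cos(s+\ep),\qquad p=-\Gamma\sin(s+\ep),\qquad v=v_{\rm e}\cos\mu s-\Omega y_{\rm e}\sin\mu s,
\end{equation}
where $\Gamma\cos\ep=\Omega x_{\rm e}$ and $\Gamma\sin\ep=-p_{\rm e}$.

\paragraph{Crossing the disk when $\mu=q$}
Let $|a|,|b|\leq 1$. During the first flight, $y$ and $v$ are $O(1/\Omega)=O(\delta/q)$. So the entry is transversal and occurs at time $\pi/2+O(\delta)$, with
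$$x_{\rm e}=\delta(1+o(1)),\qquad p_{\rm e}=-1+o(1),\qquad\Omega y_{\rm e}=2a+o(1),\qquad v_{\rm e}=O(1/\Omega).$$
It follows that $\Gamma/q\to2/\pi$ and $q\ep\to\pi/2$, and that $y=O(1/\Omega)$ in the disk.

For $s=\tau/q$ with $\tau\in[0,1]$, the pair $(p,v)$ converges in $C^{1}$ to $(-1-2\tau/\pi,-2a\sin\tau)$. Hence $p^{2}+v^{2}$ increases from the value $1$ on this interval. For $1/q\leq s\leq\pi-\ep-\pi/q$ we have $|p|>1$. Finally, put $s=\pi-\ep+\tau/q$. Since $q\pi\equiv\pi/4$ modulo $2\pi$, we have
$$qs\equiv\tau-\frac\pi4+o(1),\qquad(p,v)\to\Bigl(\frac{2\tau}\pi,\ 2a\sin\Bigl(\frac\pi4-\tau\Bigr)\Bigr),$$
in $C^{1}$ on bounded intervals of $\tau$. Let $\tau(a)$ be the smallest solution of
$$F_{a}(\tau):=\frac{4\tau^{2}}{\pi^{2}}+4a^{2}\sin^{2}\Bigl(\frac\pi4-\tau\Bigr)=1.$$
When this root exists and is simple, the exit is transversal and takes place at $\tau=\tau(a)+o(1)$. At the exit $x=-\delta(1-O(q^{-2}))$.

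Suppose that $|a|\leq\theta$. Then $4a^{2}\leq1/16$, so $\tau(a)$ lies within $1/20$ of $-\pi/2$, where $F_{a}'<-1$. The phase $\beta:=\mu s$ accumulated by the second mode in the disk thus satisfies $|\sin\beta|\geq1/2$. At the exit $p\leq-1/2$. Therefore $|x|$ exceeds $\delta$ after a time $O(\delta/q^{2})$, during which $y=O(\delta/q)$. By (\ref{convex}) there is no return to the disk in this time. Afterwards $|x|$ increases until the end of the step, which comes at a time $\pi/2+O(\delta)$ after the exit.

\paragraph{Crossing the disk when $\mu=1/q$}
Let $|a|\leq\theta$ and $|b|\leq1$. By (\ref{in}), during the first flight $y=O(\delta)$ and $v=o(1)$. At times $\pi/2+O(\delta)$ we have $y=2\delta(a+o(1))$. So the entry is transversal and occurs at such a time, with $0.9\,\delta\leq x_{\rm e}\leq\delta$ and $p_{\rm e}=-1+o(1)$. Thus $q/2\leq\Gamma\leq q$ and $\ep=O(1/q)$.

For $s\in[0,\pi]$, formula (\ref{inside}) gives $|v|\leq1/2+o(1)$ and $dv/ds=O(1)$. On the other hand, $|dp/ds|\geq q/3$ whenever $|p|\leq2$. Hence $p^{2}+v^{2}$ stays above $1$ until $s=\pi-O(1/q)$, where it crosses $1$ transversally, with $x<0$ and $p\leq-1/2$. The phase accumulated by the second mode is $\beta=(\pi+o(1))/q$.

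Within a time $3\delta$ after the exit, $|x|$ exceeds $\delta$, while $\sigma\leq100\delta^{2}$. As before, there is no return to the disk, and the last flight has duration $\pi/2+O(\delta)$.

\paragraph{Verification of (C1)}
Set $\kappa:=\Omega\sin2\psi\,\sin\beta$. For $\mu=q$ we have $|\kappa|\geq\Omega/3$, and for $\mu=1/q$ we have $\kappa=(2\pi+o(1))\sqrt q$. In both cases $|\kappa|\to+\infty$ and $\Omega\sin2\psi\to+\infty$.

At the entry and at the exit we use the variables $(y/\zeta,\,v\sin2\psi/\zeta)$. By (\ref{in}) and (\ref{out}), the transfer matrix is
$$S=\left[\begin{pmatrix}\cos2\psi&1\\1&0\end{pmatrix}+o(1)\right]\begin{pmatrix}\cos\beta&o(1)\\-\kappa&\cos\beta\end{pmatrix}\left[\begin{pmatrix}1&0\\\cos2\psi&-1\end{pmatrix}+o(1)\right].$$
Therefore $S_{11}/\kappa\to-1$, while the other entries of $S/\kappa$ tend to $0$. This proves (C1) for large $q$.

\paragraph{Verification of (C2)}
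Let $\mu=q$. For $a=1/\sqrt2$ we have
$$F_{a}(\tau)=\frac{4\tau^{2}}{\pi^{2}}+1-\sin2\tau.$$
This is larger than $1$ for every $\tau<0$. At $\tau=0$ we have $F_{a}=1$, $\partial_{\tau}F_{a}=-2$ and $\partial_{a}F_{a}>0$. So we can fix, independently of $q$, a small interval $I$ centered at $1/\sqrt2$ on which $\tau(a)$ is a simple root, is close to $0$, and has the sign of $a-1/\sqrt2$.

For $a\in I$ the exit occurs at time $\pi/2+O(\delta)$, with
$$x=-\delta(1+o(1)),\qquad p=\frac2\pi\tau(a)+o(1),\qquad y=O(1/\Omega),\qquad v\geq\frac12.$$
Within a time $3\delta/q$ the coordinate $y$ exceeds $\delta$, while $\sigma\leq100\delta^{2}$. So there is no return to the disk, and $y$ increases until $v$ vanishes. This happens at a time $(\pi/2+O(1/\Omega))/q$ after the exit. Since $q\delta\to0$, the instant $t_{*}:=\pi/2+1/q$ falls inside this flight.

We now rescale time so that the two frequencies become $1/q$ and $1$, and we apply (\ref{out}) to the mode $(x,p)$, with $\xi=O(1/(q\Omega))$. With $p$ denoting its value at the exit, at the end of the transition we find
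$$b^{-}=-\frac12+o(1),\qquad a^{-}=-\frac12+o(1)+\Bigl(\frac\pi2+o(1)\Bigr)\sqrt q\;p.$$
Thus $a^{-}\to-\infty$ at the left endpoint of $I$, and $a^{-}\to+\infty$ at the right endpoint. This proves (C2) for large $q$.

\paragraph{Smoothing}
A single mode has $\ell=\pi+o(1)$ and spends at most a time $\pi/\Omega$ in the disk. Hence $W=O(\Omega)=O(q^{5/2})$. We fix $q\geq100$ so large that (C1) and (C2) hold for $m_{0}$, that $W<q^{3}/4000$, and that $4\log\Omega<q/20$. We then consider
$$m_{n}(\sigma):=1+\frac{\Omega^{2}-1}{1+(\sigma/\delta^{2})^{n}}.$$
These functions converge to $m_{0}$ boundedly, and locally uniformly away from $\sigma=\delta^{2}$.

Take nodes for $m_{n}$ that converge to one of the nodes studied above. Along a subsequence the trajectories converge uniformly, and $\sigma$ converges in $C^{1}$. The limit solves the system with $m_{0}$ wherever $\sigma\neq\delta^{2}$. Since the crossings found above are transversal, it coincides with the trajectory we have computed. The end of the step is a simple zero located outside the disk, so the durations converge. The coefficients $c$ converge in $L^{1}$, so the transfer matrices and $W$ converge as well.

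By compactness, (C1), (C2) and the bound on $W$ hold for $m_{n}$ when $n$ is large. Since $m_{n}$ is monotone with values in $[1,\Omega^{2}]$, we also have $V\leq4\log\Omega$. Hence $m_{*}:=m_{n}$ is cascading.

Finally, the level $\Ham=E$ is contained in $\{\sigma<2\}$, and (C1)--(C3) are strict inequalities on compact sets. So they persist under small perturbations of $m_{*}$ in $C^{1}([0,2])$. The theorem now follows from Proposition~\ref{prop:crit}.\qed

\subsection{Proof of Theorem~\ref{thm:osgood}}

Fix $T>0$ and consider a Galerkin approximation. The letter $K$ denotes constants that do not depend on $N$, on $k$, on $\rho$, or on $t\in[0,T]$.

\paragraph{Low frequencies}
We have $\sum p_{k}^{2}\leq\Ham_{0}$. If $\gamma=1$, then $\sigma\leq K$. If $\gamma=2$, then $m$ is integrable and uniformly continuous, hence bounded. In this case we use
$$\sum_{\lk\leq\rho}x_{k}^{2}\leq\rho^{2}|u(t)|^{2}\leq K\rho^{2}.$$
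In both cases $c\leq K$, and for every $\rho\geq1$ we obtain
\begin{equation}\label{low}
|\sigma'|\leq K\rho^{\gamma}+\sum_{\lk>\rho}\lk|z_{k}|^{2}.
\end{equation}
For $\lk<1$, Gronwall's lemma gives $|z_{k}(t)|\leq K|z_{k}(0)|$.

\paragraph{High frequencies}
Let $Y(t):=1+t+\int_{0}^{t}|\sigma'(s)|\,ds$. We claim that
\begin{equation}\label{high}
|z_{k}(t)|^{2}\leq K|z_{k}(0)|^{2}\exp\left(K\varphi(\lk)Y(t)\right)\qquad\mbox{if }\lk\geq1.
\end{equation}
We use the approximate energies of \cite{dgcs,cjs}, as in \cite{gg-gap}, but we estimate the oscillation of $c$ in $L^{1}$ rather than in $L^{\infty}$.

Fix $t$, and extend $\sigma$ as a constant after time $t$. By (\ref{omega}), for $0\leq h\leq\ep$ we have
$$\int_{0}^{t}|c(s+h)-c(s)|\,ds\leq L\omega(\ep)\int_{0}^{t}\Bigl(1+\frac{|\sigma(s+h)-\sigma(s)|}\ep\Bigr)ds\leq L\omega(\ep)Y(t).$$
Let $c_{\ep}(s)$ be the mean of $c$ over $[s,s+\ep]$, increased by $\omega(\ep)$ in the weakly hyperbolic case. Then
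$$\int_{0}^{t}|c_{\ep}'|\,ds\leq L\frac{\omega(\ep)}\ep Y(t),\qquad\int_{0}^{t}|c_{\ep}-c|\,ds\leq(L+1)\omega(\ep)Y(t).$$
The energy $\mathcal E:=p_{k}^{2}+c_{\ep}x_{k}^{2}$ satisfies
$$\mathcal E'\leq\Bigl(\frac{|c_{\ep}'|}{c_{\ep}}+\lk\frac{|c_{\ep}-c|}{\sqrt{c_{\ep}}}\Bigr)\mathcal E.$$

In the strictly hyperbolic case we take $\ep=1/\lk$. The integral of the bracket is then at most $K\lk\omega(1/\lk)Y(t)$, and (\ref{high}) follows from (S).

In the weakly hyperbolic case we define $\ep$ by $\ep\sqrt{\omega(\ep)}=1/\lk$. The integral of the bracket is at most $KY(t)/\ep$, and $1/\ep\leq\Lambda\varphi(\lk)$ by (S). Moreover, $c_{\ep}\leq K$ because $\ep$ is bounded. By (\ref{omega}) we also have
$$\frac1{c_{\ep}}\leq\frac1{\omega(\ep)}\leq\frac{1+1/\ep}{\omega(1)}\leq Ke^{\varphi(\lk)}.$$
Again (\ref{high}) follows.

\paragraph{Conclusion}
We insert (\ref{high}) in (\ref{low}) and minimize over $\rho$. This gives $Y'\leq K\Theta(KY)$ with $K\geq1$, and hence
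$$\int_{K}^{KY(T)}\frac{dr}{\Theta(r)}\leq K^{2}T.$$
By our assumption, $Y(T)$ is bounded independently of $N$. Therefore $|z_{k}(t)|^{2}\leq K|z_{k}(0)|^{2}e^{K\varphi(\lk)}$ on $[0,T]$. Lemma~\ref{lem:compact} and a diagonal argument in $T$ give a global solution. It satisfies the same estimate, and its regularity follows by dominated convergence.\qed

\subsection{Proof of Theorem~\ref{thm:energy}}

\paragraph{Tail energies}
Consider a Galerkin approximation. Following \cite{gg-energy}, we set
$$\sigma_{\rho}:=\sum_{\lk\leq\rho}x_{k}^{2},\qquad F_{\rho}:=\Ham-\sum_{\lk\leq\rho}p_{k}^{2}-M(\sigma_{\rho}).$$
By (\ref{sh}), $\sigma$ is bounded in terms of $\Ham_{0}$. Therefore $F_{\rho}$ is comparable with $\sum_{\lk>\rho}|z_{k}|^{2}$, with constants independent of $N$, $\rho$ and $t$. It is also nonincreasing in $\rho$ and at most $\Ham_{0}$. We have
$$F_{\rho}'=\left(m(\sigma)-m(\sigma_{\rho})\right)\sigma_{\rho}',\qquad|\sigma_{\rho}'|\leq\sum_{\lk\leq\rho}\lk|z_{k}|^{2}\leq\int_{0}^{\rho}\sum_{\lk>s}|z_{k}|^{2}\,ds.$$
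Since $m$ is locally Lipschitz, we deduce that
\begin{equation}\label{tail}
|F_{\rho}'|\leq KF_{\rho}\int_{0}^{\rho}F_{s}\,ds.
\end{equation}

\paragraph{Uniform smallness of the tails}
If $R(\rho)=0$ for some $\rho$, then Lemma~\ref{lem:compact} applies at once, so we assume that $R>0$. For integers $1\leq i_{0}\leq i_{1}$ we set
$$G_{i}(t):=F_{2^{i}}(t)+R(2^{i}),\qquad\Phi(t):=\sum_{i=i_{0}}^{i_{1}}2^{-i}\Bigl(\log\frac1{G_{i}(t)}-i\Bigr)^{+}.$$
Since $G_{i}(0)\leq KR(2^{i})$ and $R$ is nonincreasing, (\ref{logint}) implies that $\Phi(0)\to+\infty$ as $i_{1}\to+\infty$, uniformly in $N$.

At a given time, let $j_{1}<\ldots<j_{\nu}$ be the indices whose terms in $\Phi$ are positive. Then $F_{s}\leq e^{-j_{h}}$ for $s\geq2^{j_{h}}$, and therefore
$$\int_{0}^{2^{j_{l}}}F_{s}\,ds\leq2^{j_{1}}\Ham_{0}+\sum_{h=2}^{l}2^{j_{h}}e^{-j_{h-1}}.$$
We also have $\sum_{l\geq h}2^{j_{h}-j_{l}}\leq2$. By (\ref{tail}), for almost every $t$ it follows that
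$$-\Phi'(t)\leq K\sum_{l=1}^{\nu}2^{-j_{l}}\int_{0}^{2^{j_{l}}}F_{s}\,ds\leq2K(\Ham_{0}+1).$$
This bound does not depend on $i_{0}$, $i_{1}$ or $N$.

Given $T$ and $i_{0}$, we can thus choose $i_{1}$ so that $\Phi>0$ on $[0,T]$ for every $N$. At each time some term of $\Phi$ is positive, and hence $F_{2^{i_{1}}}\leq e^{-i_{0}}$ on $[0,T]$. Since $i_{0}$ is arbitrary, Lemma~\ref{lem:compact} and a diagonal argument give a global solution. The convergence is strong, so its Hamiltonian is constant.\qed

\subsection{Proof of Corollary~\ref{cor}}

Theorem~\ref{thm:energy} shows that (i) implies (ii).

Suppose that (i) fails. Let $u$ be the solution given by Theorem~\ref{thm:blow} with $m=m_{*}$. Its data satisfy $R(\rho)\leq e^{-\varphi(\rho)}$ for large $\rho$, because $\varphi$ is nondecreasing. It suffices to show that every solution $\tilde u$ with the same data and constant Hamiltonian coincides with $u$ on $[0,T)$. Indeed, $\tilde u$ then cannot be global, since $(u,u')$ has no limit at $T$.

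Assume that $(\tilde u,\tilde u')=(u,u')$ at some time $t_{0}<T$. The derivation of (\ref{tail}) uses only the constancy of $\Ham$, so it applies to $\tilde u$. Therefore $D_{\rho}:=\int_{0}^{\rho}F_{s}\,ds$ satisfies $D_{\rho}'\leq KD_{\rho}^{2}$. Moreover, $D_{\rho}(t_{0})\leq K\sum_{k}\lk|z_{k}(t_{0})|^{2}<+\infty$. So $D_{\rho}$ is bounded independently of $\rho$ for a short time after $t_{0}$.

On that interval, (\ref{tail}) gives $F_{s}(t)\leq KF_{s}(t_{0})$ for every $s$. Integrating in $s$, we obtain
$$\sum_{\lk>\rho}\lk|z_{k}(t)|^{2}\leq K\sum_{\lk>\rho}\lk|z_{k}(t_{0})|^{2}\qquad\forall\rho\geq0.$$
Hence $(\tilde u,\tilde u')$ is continuous there with values in $D(A^{3/4})\times D(A^{1/4})$, and $\tilde u=u$ on this interval by Theorem~\ref{thm:ap}. By continuation, $\tilde u=u$ on $[0,T)$.\qed

\end{document}
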